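\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Fp}{\mathbf{F}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
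\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nrp}{Nrp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\DM}{\mathbf{DM}}

\title{Retract rationality of simple groups of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which of the groups $\SL_1(A)/\mu_m$ are retract rational, for every central simple algebra $A$ of index prime to the characteristic and every divisor $m$ of its degree. The answer depends only on the index of $A$ and the order of the center of the group, and it also holds for outer forms of odd degree. This extends to all isogeny types the theorem of Baek and Merkurjev on $\SL_1(A)$, which was conjectured by Suslin. The proof uses Steenrod operations on the \v{C}ech simplicial scheme of a Severi--Brauer variety, and detects their values in the cohomology of a finite Hopf algebra.
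\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A reductive group is a rational variety over an algebraically closed field, but over an arbitrary field $F$ it need only be unirational. One would like to read off from the classification of a group how close it is to being rational. Recall that a variety is \emph{retract rational} if some dense open subset is a retract of an open subset of an affine space. Rational and stably rational varieties have this property. For groups of type $A$, the two extreme isogeny types behave very differently.

\begin{ex}
Let $A$ be a central simple $F$-algebra. The adjoint group $\PGL_1(A)$ is open in the projective space $\Pp(A)$, so it is always rational.
\end{ex}

\begin{ex}
For the simply connected group $\SL_1(A)$, the group of $R$-equivalence classes is the reduced Whitehead group $\SK_1(A)$ \cite[\S18]{Vos}. It vanishes when the index of $A$ is square-free \cite{Wang}, but not in general \cite{Pla}. Suslin conjectured that if the index is not square-free, then $\SK_1(A_K)\neq0$ for some field extension $K/F$. Merkurjev proved this for index divisible by $4$ \cite{Me93}, and Baek and Merkurjev have recently proved it in general \cite{BM}. It follows that $\SL_1(A)$ is retract rational exactly when the index of $A$ is square-free.
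\end{ex}

The goal of this paper is to treat the groups $\SL_1(A)/\mu_m$ that lie in between. The answer cannot be read off from the simply connected cover. For instance, if $D$ is a division algebra of degree $4$ in characteristic not $2$, then $\SL_1(D)$ is not retract rational, whereas $\SL_1(D)/\mu_2$ is a special orthogonal group and is rational. We show that this is essentially the only accident.

Every absolutely almost simple group of type $A_{N-1}$ is a central quotient of $\SL_1(A)$ or of $\SU(A,\tau)$. Here $A$ is a central simple algebra of degree $N$, over $F$ in the first (inner) case and over a separable quadratic extension of $F$ in the second (outer) case.

\begin{thm}\label{thm:main}
Let $F$ be an infinite field, and let $G$ be an absolutely almost simple $F$-group of type $A_{N-1}$. Assume that $G$ is inner or that $N$ is odd. Let $e$ be the order of the group scheme $Z(G)$, let $d$ be the index of the algebra $A$, and assume that $d$ is invertible in $F$. Then the following are equivalent:
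\begin{enumerate}
\item $G$ is retract rational;
\item $G(K)/R=1$ for every field extension $K/F$;
\item for every prime $p$ dividing $e$, either $p^2\nmid d$, or else $p=2$, $8\nmid d$ and $4\nmid e$.
\end{enumerate}
\end{thm}

The point of Theorem~\ref{thm:main} is that $A$ is arbitrary. For example, $\SL_1(D)/\mu_3$ is not stably rational for any division algebra $D$ of degree $9$ over $\Q$, and neither is $\SL_1(D)/\mu_4$ for any $D$ of degree $8$.

The group $\SL_1(A)/\mu_m$ with center of order $e$ is stably birational to
\[
G_e(A)=\{(x,c)\in\GL_1(A)\times\Gm \mid \Nrd(x)=c^e\}.
\]
Most of our work goes into the following statement.

\begin{thm}[Theorems~\ref{thm:odd} and~\ref{thm:two}]\label{thm:generic}
Let $p$ be a prime invertible in $F$. Let $D$ be a central division $F$-algebra of exponent $p$, whose degree is $p^2$ if $p$ is odd and $8$ if $p=2$. If $\xi$ is the generic point of $\SL_1(D)$, then $(\xi,1)$ is not $R$-trivial in $G_p(D)$.
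\end{thm}

To prove it, we regard $\SL_1(D)$ as a fiber of $\Nrd\colon\GL_1(D)\to\Gm$. This family is locally trivial over the \v{C}ech simplicial scheme $\cX$ of the Severi--Brauer variety of $D$. Its monodromy relates motivic cohomology classes on $\SL_1(D)$ to classes on $\cX$, which we call their \emph{variations}. Variations are compatible with Steenrod operations, and we detect them in the cohomology of the Hopf algebra $\Fp_p[z]/(z^{\deg D})$.

For odd $p$, we show that if $(\xi,1)$ were $R$-trivial, then a certain class of weight $2$ would be a variation. A Steenrod operation rules this out. For $p=2$, we show instead that a certain codimension $3$ cycle on $\SL_1(D)$ would come from varieties over which the index of $D$ drops. Such varieties satisfy a vanishing line in motivic cohomology, and the variation of the cycle violates it.

\subsection*{Vista}
We do not treat indices divisible by the characteristic. Nor do we treat outer forms of even degree. For those, condition (3) is still necessary, but it is not sufficient, since there are adjoint groups with nontrivial $R$-equivalence \cite{Me96}. Our methods also leave the following open.

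\begin{question}
Are the groups satisfying the conditions of Theorem~\ref{thm:main} stably rational?
\end{question}

\subsection*{Comparison with other works}
The closest result is \cite[Theorem~9.1 and Corollary~9.2]{BM}, which treats $G=\SL_1(A)$ and also covers indices divisible by the characteristic. In the situation of Theorem~\ref{thm:generic}, it says that $\xi$ cannot be joined to $1$ by a rational curve in $\SL_1(D)$. We exclude rational curves in the larger group $G_p(D)$. The proof in \cite{BM} uses cycle modules and the absence of torsion in low-dimensional Chow groups of Severi--Brauer varieties. We do not use it, so for odd $p$ we obtain another proof of Suslin's conjecture, at the price of using the norm residue theorem. We do use \cite{Me93} for algebras of index $4$.

The equivalence of (1) and (2) for all simply connected groups is due to Sawant \cite{Saw}. Examples of non-rational semisimple groups over specially constructed fields can be found in \cite{Pla,CP,Me96}. The quotient by symmetric elements that appears in Lemma~\ref{lem:relations} was studied by Monastyrnyi and Yanchevskii \cite{MY}, in connection with spinor groups.

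The use of Steenrod operations on \v{C}ech simplicial schemes is Voevodsky's \cite{V03b,V11}. Degree $4$ invariants of $\SK_1$ were constructed by motivic methods in \cite{Su06,Kahn}, and our class $w$ in Section~\ref{sec:odd} is of the same kind. For algebras of prime degree $p$, a torsion cycle of codimension $p+1$ on $\SL_1(D)$ was studied in \cite{KM}. The leading terms of Section~\ref{sec:cech} are edge maps of a weight spectral sequence in the sense of \cite{Bon}. The idea of discarding the boundary of a variety by working modulo a class of anisotropic varieties comes from Vishik's isotropic motives \cite{Vis}.

\subsection*{Summary}
In Section~\ref{sec:recall} we reduce to the groups $G_e(A)$, and in Section~\ref{sec:positive} we prove the positive part of Theorem~\ref{thm:main}. Section~\ref{sec:cech} is about the cohomology of $\cX$, and Section~\ref{sec:variation} is about variations. We prove Theorem~\ref{thm:generic} in Sections~\ref{sec:odd} and~\ref{sec:two}, and deduce Theorem~\ref{thm:main} in Section~\ref{sec:end}.

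\subsection*{Notation}
All base fields are infinite. We write $H^{a,b}(-,\Lambda)$ for motivic cohomology of degree $a$ and weight $b$. Once a prime $p$ is fixed, omitted coefficients are $\Z/p$, and $\Ch=\CH/p$. We denote by $\beta$ the Bockstein and by $P^i$ the reduced powers, with $P^i=\mathrm{Sq}^{2i}$ if $p=2$ \cite{V03a,HKO}. Connecting homomorphisms are denoted by $\partial$.

\section{Recollection on $R$-equivalence}\label{sec:recall}

In this section we replace the groups in Theorem~\ref{thm:main} by more convenient ones.

Let $H$ be a connected reductive $F$-group and $K/F$ a field extension. A point $h\in H(K)$ is \emph{$R$-trivial} if there is a rational map $\A^1_K\dashrightarrow H_K$ taking the value $h$ at $0$ and the value $1$ at $1$. Such points form a normal subgroup, and the quotient is $H(K)/R$. We call $H$ \emph{universally $R$-trivial} if this quotient is trivial for all $K$.

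The set $H(K)/R$ can be computed on any dense open subset of $H$ \cite[Proposition~11]{CTS}. Hence retract rational groups are universally $R$-trivial, and both properties depend only on the stable birational class of $H$.

The group $G_e(A)$ is defined for every $e\ge1$. It is an extension of $\Gm$ by $\SL_1(A)$, so it is connected and reductive. If $A$ has center $Z$, a separable quadratic extension of $F$, and $\tau$ is a unitary $Z/F$-involution, we let $T$ be the norm one torus of $Z/F$ and set
\[
U_e(A,\tau)=\{(x,c)\in \mathrm{U}(A,\tau)\times T\mid \Nrd(x)=c^e\}.
\]

\begin{lem}\label{lem:birational}
Let $G$, $A$ and $e$ be as in Theorem~\ref{thm:main}. Then $G$ is stably birational to $G_e(A)$ in the inner case and to $U_e(A,\tau)$ in the outer case. Moreover, for any $e$, the stable birational class of $G_e(A)$ depends only on $e$ and the Brauer class of $A$.
\end{lem}

\begin{proof}
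Write $N=me$. The homomorphism $\SL_1(A)\times\Gm\to G_e(A)$ given by $(g,\lambda)\mapsto(\lambda g,\lambda^m)$ is surjective with kernel $\mu_m$. So $G_e(A)$ is a $\Gm$-torsor over $G=\SL_1(A)/\mu_m$. In the outer case, the same formula makes $U_e(A,\tau)$ a $T$-torsor over $G$, induced from a torsor under $T[m]$. Its class in $H^1(F(G),T)$ is killed by $2$ and by the odd number $m$, so it vanishes. Since $T$ is rational, the first claim follows.

For the second, use the big cell $x=u^-\cdot\mathrm{diag}(x_1,\dots,x_r)\cdot u^+$ of $\GL_r(D)$, and replace the coordinate $x_1$ by $x_1\cdots x_r$. This shows that $G_e(M_r(D))$ is birational to the product of $G_e(D)$ and an affine space.
\end{proof}

\section{Retract rational groups}\label{sec:positive}

In this section we prove that (3) implies (1) in Theorem~\ref{thm:main}.

\begin{defn}
Let $H$ be a connected reductive $F$-group. A point of $H(K)$ is \emph{liftable} if it is the image of a $K$-point under an $F$-morphism $V\to H$, where $V$ is open in an affine space.
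\end{defn}

Liftable points form a subgroup containing $H(F)$, and they are preserved by any $F$-rational map that is defined at them. If the generic point of $H$ is liftable, then $H$ is retract rational. Conversely, if $H$ is retract rational, then all its points are liftable, because the $H(F)$-translates of a dense open subset cover $H$.

\begin{prop}\label{prop:inner}
Let $A$ have index $d$ invertible in $F$, and assume that $d$ and $e$ satisfy condition (3) of Theorem~\ref{thm:main}. Then $G_e(A)$ is retract rational.
\end{prop}

\begin{proof}
We may assume that $A$ is a division algebra. Let $(x,c)$ be the generic point of $G_e(A)$, so that $x$ lies over the generic point of $\GL_1(A)$. It suffices to show that for every prime $p$, some power of $(x,c)$ with exponent prime to $p$ is liftable. Write $A=D\otimes D'$, where $\deg D$ is a power of $p$ and $q=\deg D'$ is prime to $p$. Write $e=e_pe'$ in the same way.

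We claim that all points of $G_{e_p}(D)$ are liftable. By (3), there are three cases.
\begin{itemize}
\item If $e_p=1$, then the group is $\GL_1(D)$.
\item Suppose that $p\mid e_p$ and $\deg D\mid p$, and put $j=e_p/\deg D$. Then $(y,b)=(yb^{-j},1)(b^j,b)$, and $yb^{-j}$ is a product of commutators in $\GL_1(D)$ by \cite{Wang}. Both factors are liftable.
\item If $e_p=2$ and $\deg D=4$, then the group is stably birational to $\SL_1(D)/\mu_2$. This is the special orthogonal group of an algebra with involution of degree $6$ \cite[\S15.D]{KMRT}, which is rational by the Cayley transform.
\end{itemize}

Let $\alpha\colon\GL_1(A)\dashrightarrow\GL_1(D)$ represent the Dieudonn\'e determinant of the generic element acting on the right $D$-module $A$. Then $\Nrd\alpha(x)=\Nrd(x)^q$, so $(\alpha(x),c^{qe'})$ is a point of $G_{e_p}(D)$. Applying the morphism
\[
G_{e_p}(D)\to G_e(A),\qquad (y,b)\mapsto(y^{e'}\otimes1,\,b^q),
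\]
we see that $(\alpha(x)^{e'}\otimes1,\,c^{q^2e'})$ is liftable. It differs from $(x,c)^{q^2e'}$ by a factor $(f(x),1)$, where $f$ is a rational map on $\GL_1(A)$. That factor is liftable as well.
\end{proof}

\begin{prop}\label{prop:outer}
In the outer case of Theorem~\ref{thm:main}, condition (3) implies that $U_e(A,\tau)$ is retract rational.
\end{prop}

\begin{proof}
The group $\mathrm U(A,\tau)$ is rational, by the Cayley transform $y\mapsto y\,\tau(y)^{-1}$ on the affine space $y+\tau(y)=1$. Let $(x,c)$ be the generic point of $U_e(A,\tau)$. Then $(x,c)^e=(x^e,\Nrd x)$ is a function of $x$, so it is liftable. Since $e$ is odd, it remains to lift $(x,c)^2$.

Choose $\theta\in Z$ of trace $1$. For $b$ in a neighborhood of $1$ in $R_{Z/F}\GL_1(A)$, there is a unique symmetric element $s$ such that $y=\theta bs$ satisfies $y+\tau(y)=1$. Indeed, this is a square linear system in $s$, which reads $s=1$ when $b=1$. Put $\psi(b)=\tau(\theta)\theta^{-1}\,y\,\tau(y)^{-1}$. This is a unitary element with reduced norm $\Nrd(b)/\tau(\Nrd b)$. We get a rational map
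\[
R_{Z/F}G_e(A)\dashrightarrow U_e(A,\tau),\qquad (b,a)\mapsto(\psi(b),\,a/\tau(a)),
\]
which is defined at the identity and hence at $(x,c)$. Its source is retract rational by Proposition~\ref{prop:inner}, so $(\psi(x),c^2)$ is liftable. This point differs from $(x,c)^2$ by a rational function of $x$.
\end{proof}

\section{The motive of the \v{C}ech simplicial scheme}\label{sec:cech}

In this section and the next, $F$ is perfect, $p$ is a prime invertible in $F$, and $D$ is a central division algebra of degree $n=p^k$ and exponent $p$. We write $X$ for its Severi--Brauer variety.

We work in the category $\DM(F,\Lambda)$ of effective motives \cite{MVW}, where $\Lambda$ is $\Z_{(p)}$ or $\Z/p$, and we denote its unit by $\one$. Purely inseparable extensions do not affect motivic cohomology with these coefficients. We therefore pass to perfect closures of function fields without comment.

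Let $\cX$ be the motive of the \v{C}ech simplicial scheme $X^{\bullet+1}$, and define $\tX$ by the triangle
\[
\cX\to\one\to\tX.
\]
Then $M(X)\otimes\tX=0$, and $\tX$ does not change if $D$ is replaced by a Brauer equivalent algebra \cite[Appendix~B]{V03b}. For smooth $U$ we write $U\times\cX$ for $M(U)\otimes\cX$, and similarly for $\tX$. Recall that
\begin{equation}\label{eq:chow}
H^{a,b}(U,\Lambda)=0\quad\text{for }a>2b,\qquad H^{2b,b}(U,\Lambda)=\CH^b(U)\otimes\Lambda.
\end{equation}

The norm residue theorem says that the map from $H^{a,b}(-,\Z/p)$ to \'etale cohomology is bijective for $a\le b$ and injective for $a=b+1$, on pointed smooth simplicial schemes \cite[Theorem~6.17]{V11}. The \'etale cohomology of $U\times\tX$ vanishes, and its motivic cohomology is killed by $n$. Hence
\begin{equation}\label{eq:BL}
H^{a,b}(U\times\tX,\Z/p)=0\ \text{ for }a\le b+1,\qquad H^{a,b}(U\times\tX,\Z_{(p)})=0\ \text{ for }a\le b+2.
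\end{equation}
The same theorem gives an injection
\begin{equation}\label{eq:H3}
H^{4,2}(\tX)\simeq H^{3,2}(\cX)\hookrightarrow H^3_\et(F,\mu_p^{\otimes2}).
\end{equation}
This injection exists for any nonempty smooth scheme in place of $X$, and it is natural in that scheme.

\begin{lem}\label{lem:support}
Let $U$ be smooth and $W\subset U$ closed. Suppose that $H^{a-2i,b-i}(\tX_{F(w)})=0$ for every point $w\in W$, where $i$ is the codimension of $w$ in $U$. Then the restriction
\[
H^{a,b}(U\times\tX)\to H^{a,b}((U-W)\times\tX)
\]
is injective.
\end{lem}

\begin{proof}
A class in the kernel comes from cohomology with supports in $W$. By purity and continuity, the lifted class vanishes near the generic points of $W$. So it comes from a smaller closed subset, and we conclude by noetherian induction.
\end{proof}

Next, we construct an invariant of classes on $\cX$. Consider the spectral sequence
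\begin{equation}\label{eq:ss}
E_1^{s,t}=H^{t,b}(X^{s+1},\Lambda)\Rightarrow H^{s+t,b}(\cX,\Lambda).
\end{equation}
It vanishes for $t>2b$ by \eqref{eq:chow}. So for $s\ge0$ there is an edge map
\[
\ell\colon H^{2b+s,b}(\cX)\to H^s(\Ch^b(X^{\bullet+1})),
\]
which we call the \emph{leading term}. We write $d$ for the differential of the complexes $\CH^b(X^{\bullet+1})$ and $\Ch^b(X^{\bullet+1})$.

Over $\bar F$, the Chow ring of $X^{s+1}$ is $\Z[h_0,\dots,h_s]/(h_0^n,\dots,h_s^n)$. Over $F$, the variety $X^{s+1}$ is an iterated projective bundle over $X$. Its Chow ring is therefore generated over $\CH(X)$ by the divisor classes $z_i=h_i-h_{i-1}$. Karpenko proved that for a division algebra of $p$-power degree, the map $\Ch^j(X)\to\Ch^j(X_{\bar F})$ is zero for all $j>0$ \cite[Proposition~2.1.1]{Kar}. So the image of $\Ch(X^{s+1})$ in $\Ch(X^{s+1}_{\bar F})$ is
\[
\Omega^s=\Fp_p[z_1,\dots,z_s]/(z_1^n,\dots,z_s^n).
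\]

The complex $\Omega^\bullet$ is the cobar complex of the Hopf algebra $\Fp_p[z]/(z^n)$ with $z$ primitive. The dual algebra is a tensor product of $k$ truncated polynomial algebras of height $p$. Hence \cite[\S\S3.1--3.2]{Rav}
\begin{equation}\label{eq:ext}
H^*(\Omega^\bullet)=\begin{cases}\Fp_2[a_0,\dots,a_{k-1}]&\text{if }p=2,\\[2pt]
\bigwedge(a_0,\dots,a_{k-1})\otimes\Fp_p[b_0,\dots,b_{k-1}]&\text{if $p$ is odd.}\end{cases}
\end{equation}
Here, with $z=z_1$, the class $a_i$ is represented by $z^{p^i}$, and $b_i$ by the reduction of the integral polynomial $d(z^{p^{i+1}})/p$.

\begin{defn}
For $\alpha\in H^{2b+s,b}(\cX)$ with $s\ge0$, we let $\eps(\alpha)\in H^s(\Omega^\bullet)$ be the image of $\ell(\alpha)$.
\end{defn}

\begin{lem}\label{lem:edge}
Let $\alpha$ and $\alpha'$ be classes for which $\eps$ is defined.
\begin{enumerate}
\item We have $\eps(\alpha\alpha')=\pm\eps(\alpha)\eps(\alpha')$.
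\item If $u$ represents $\ell(\alpha)$, then $P^iu$ represents $\ell(P^i\alpha)$.
\item If the reduction of $u\in\CH^b(X^{s+1})$ represents $\ell(\alpha)$, then the reduction of $\pm d(u_{\bar F})/p$ represents $\eps(\beta\alpha)$. In particular, $\ell(\alpha)=0$ implies $\eps(\beta\alpha)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The spectral sequence \eqref{eq:ss} is multiplicative, with the Alexander--Whitney product on $E_1$. This gives (1). It comes from the filtration of the realization of $X^{\bullet+1}$ with layers $\Sigma^sX^{s+1}_+$, and $P^i$ commutes with suspension. This gives (2).

For (3), choose a double complex $C^{s,t}$ of torsion-free groups which gives rise to \eqref{eq:ss} with $\Z_{(p)}$-coefficients, and let $d'$ be its internal differential. By \eqref{eq:chow} we may truncate it so that $C^{s,t}=0$ for $t>2b$. The class $\alpha$ is the reduction of a cochain $(u_s,u_{s+1},\dots)$ with $u_{s+j}\in C^{s+j,2b-j}$. After adding a coboundary and a multiple of $p$, we may assume that $u_s$ represents $u$. The total differential of this cochain is divisible by $p$, and the quotient represents $\beta\alpha$. The first component of the quotient is $(du_s\pm d'u_{s+1})/p$. Its class $u'\in\CH^b(X^{s+2})_{(p)}$ satisfies $pu'=du$. Since the Chow groups over $\bar F$ are torsion-free, we get $u'_{\bar F}=d(u_{\bar F})/p$.
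\end{proof}

Finally, we introduce two classes of weight $1$. For $b=1$ and $\Lambda=\Z_{(p)}$, the spectral sequence \eqref{eq:ss} has only two rows: the constant cosimplicial group $F^\times_{(p)}$, and the Picard groups. So
\[
H^{3,1}(\cX,\Z_{(p)})=H^1(\Pic(X^{\bullet+1}))_{(p)}.
\]
Let $\delta$ be the class of the cocycle $z$. We use the same letter for its reduction modulo $p$. Since $D$ has exponent $p$, the class $ph_0$ is defined over $F$, and $d(ph_0)=pz$. Thus $p\delta=0$, and we can choose
\[
\gamma\in H^{2,1}(\cX)\quad\text{with}\quad\beta\gamma=\delta.
\]
We have $\ell(\delta)=[z]$. We also have $\eps(\gamma)=0$, since $\Omega^0$ is concentrated in weight $0$. By \eqref{eq:chow}, the restriction of $\delta$ to $X$ vanishes.

\section{The variation of a cohomology class}\label{sec:variation}

In this section and the next two, we put $G=\SL_1(D)$ and $H=\GL_1(D)$. Let $M(H,G)$ be the cone of $M(G)\to M(H)$. Let $[\Nrd]\in H^{1,1}(M(H,G),\Lambda)$ be the pullback of the tautological class along the map of pairs $\Nrd\colon(H,G)\to(\Gm,1)$.

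\begin{defn}
A class $y\in H^{a,b+1}(G,\Lambda)$ \emph{has variation} $t\in H^{a,b}(\cX,\Lambda)$ if
\[
\partial(y|_{G\times\cX})=\pm[\Nrd]\cdot t\quad\text{in }H^{a+1,b+1}(M(H,G)\otimes\cX,\Lambda).
\]
\end{defn}

\begin{lem}\label{lem:variation}
Let $y$ be a class with $\Z/p$-coefficients that has variation $t$.
\begin{enumerate}
\item If $\Theta$ is a composite of the operations $\beta$ and $P^i$, then $\Theta y$ has variation $\Theta t$.
\item Let $\alpha$ be a class on $\cX$ such that $y\alpha=0$ on $G\times\cX$. If $\eps(t\alpha)$ is defined, then it is zero.
\end{enumerate}
\end{lem}

\begin{proof}
The class $[\Nrd]\cdot t$ is pulled back from the $\Gm$-suspension of $t$. So (1) holds because Steenrod operations commute, up to sign, with both suspensions.

For (2), we have $[\Nrd]\cdot t\alpha=0$. Over $S=X^{s+1}$, the algebra $D$ is the endomorphism algebra of a vector bundle with a tautological line subbundle. After pulling back to an affine bundle over $S$, this subbundle is the image of an idempotent $\iota$. The cocharacter $\lambda\mapsto\lambda\iota+1-\iota$ splits $\Nrd$, so it identifies the pair $(H,G)$ with $G\times(\Gm,1)$. Hence
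\[
H^{j+1,b+1}(M(H,G)\otimes M(S))\simeq H^{j,b}(G\times S).
\]
This group vanishes for $j>2b$. For $j=2b$ it is $\Ch^b(S)$, because $\CH(\SL(\mathcal E))=\CH(S)$ for every vector bundle $\mathcal E$ on $S$ \cite[Theorem~4.2]{Su91}.

Now multiplication by $[\Nrd]$ maps \eqref{eq:ss} to the analogous spectral sequence for $M(H,G)\otimes\cX$. We have just seen that it identifies the top row of the first with the top row of the second. So it identifies the targets of their edge maps, and $\ell(t\alpha)=0$.
\end{proof}

We now describe an obstruction to realizing a given class $t$ as a variation. Define $N$ by the triangle
\[
N\to M(X)\to\one.
\]
The pairs $(g,l)\in H\times X$ with $gl=l$ form a smooth closed subvariety of codimension $n-1$. The eigenvalue of $g$ on $l$ is a unit on this subvariety. Pushing it forward gives a class
\[
\lambda\in H^{2n-1,n}(H\times X,\Z_{(p)})=\Hom(M(H),M(X)(1)[1]).
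\]
The image of $\lambda$ in $H^{1,1}(H,\Z_{(p)})$ is the unit $\Nrd$, as one checks at the generic point of $H$. Subtracting a constant class, we may assume that $\lambda$ vanishes at $1\in H$. This does not change its image, since $\Nrd(1)=1$. We choose $\sigma$ so that
\begin{equation}\label{eq:sigma}
\begin{tikzcd}
M(G)\ar[r]\ar[d,"\sigma"]&M(H)\ar[r]\ar[d,"\lambda"]&M(H,G)\ar[d,"{[\Nrd]}"]\\
N(1)[1]\ar[r]&M(X)(1)[1]\ar[r]&\one(1)[1]
\end{tikzcd}
\end{equation}
is a morphism of triangles in $\DM(F,\Z_{(p)})$. Since $H^{0,1}(F,\Z_{(p)})=0$, the morphism $\sigma$ also vanishes at $1$.

Because $M(X)\otimes\tX=0$, the boundary map $\one[-1]\to N$ induces an isomorphism $\tX[-1]\simeq N\otimes\tX$.

\begin{defn}
Given $\varphi\colon M\to N(j)[i]$ and $t\in H^{a,b}(\cX,\Lambda)$, we let $\varphi\cap t\in H^{a+i,b+j}(M\otimes\tX,\Lambda)$ be the composite
\[
M\otimes\tX\xrightarrow{\ \varphi\ }N\otimes\tX(j)[i]\simeq\tX(j)[i-1]\to\cX(j)[i]\xrightarrow{\ t\ }\Lambda(b+j)[a+i].
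\]
\end{defn}

\begin{prop}\label{prop:realize}
Let $t\in H^{a,b}(\cX,\Lambda)$ satisfy $t|_X=0$ and $\sigma\cap t=0$. Then some $y\in H^{a,b+1}(G,\Lambda)$ has variation $t$.
\end{prop}

\begin{proof}
Consider the triangle $M(X)\to\cX\to N\otimes\cX[1]$. Since $t|_X=0$, the class $t$ factors through some $\tilde t\colon N\otimes\cX[1]\to\Lambda(b)[a]$. Put
\[
\tilde y=\tilde t(1)\circ(\sigma\otimes\cX)\in H^{a,b+1}(G\times\cX,\Lambda).
\]
Tensoring \eqref{eq:sigma} with $\cX$ shows that $\partial\tilde y=\pm[\Nrd]\cdot t$.

The class $\tilde y$ comes from $G$ if and only if it vanishes on $M(G)\otimes\tX[-1]$. The square of boundary maps
\[
\begin{tikzcd}
\tX[-1]\ar[r,"\sim"]\ar[d]&N\otimes\tX\ar[d]\\
\cX\ar[r]&N\otimes\cX[1]
\end{tikzcd}
\]
commutes up to sign. So the restriction of $\tilde y$ to $M(G)\otimes\tX[-1]$ is $\pm\sigma\cap t$, which is zero.
\end{proof}

\section{The generic element at odd primes}\label{sec:odd}

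In this section $p$ is odd and $n=p^2$. We show that $\sigma\cap\gamma^2$ is constant along rational curves in $G_p(D)$, and that it is not zero. The following lemma takes care of the residues.

\begin{lem}\label{lem:residue}
Let $E/F$ be a perfect field extension, and let $\rho\colon\one\to N_E$ be a morphism in $\DM(E,\Z/p)$. Then $\rho\cap\gamma^2=0$ in $H^{4,2}(\tX_E)$.
\end{lem}

\begin{proof}
By a transfer argument, we may assume that the absolute Galois group of $E$ is a pro-$p$-group. We may also assume that $D_E$ is not split, since otherwise $\tX_E=0$. As $\Hom(\one,\one[-1])=0$, we have
\[
\Hom(\one,N_E)=\ker(\deg\colon\Ch_0(X_E)\to\Z/p)=\Ch_0(X_E).
\]
So we may take $\rho$ to be the class of a closed point, with residue field $L\neq E$. Choose $E\subset E'\subset L$ with $L/E'$ cyclic of degree $p$. Then $\rho$ is the transfer of the class of an $L$-point of $X_{E'}$. The construction $\rho\mapsto\rho\cap\gamma^2$ commutes with transfers, so we may assume that $E'=E$.

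Let $\cL$, $\tL$ and $N_L$ be the analogues of $\cX_E$, $\tX_E$ and $N_E$ for the $E$-scheme $\Spec L$. The $L$-point of $X_E$ induces morphisms between the corresponding triangles. The transfer $\one\to M(\Spec L)$ has degree $p$, so it lifts to a morphism $\rho_L\colon\one\to N_L$, whose image in $\Hom(\one,N_E)$ is $\rho$. Hence the restriction of $\rho\cap\gamma^2$ to $\tL$ is $\rho_L\cap(\gamma|_\cL)^2$. The restriction $H^{4,2}(\tX_E)\to H^{4,2}(\tL)$ is injective by \eqref{eq:H3}. It therefore suffices to show that $(\gamma|_\cL)^2=0$.

We have $H^{i+1,1}(\cL,\Z)=H^i(\Gal(L/E),L^\times)$. By Hilbert's Theorem~90, the integral Bockstein embeds $H^{2,1}(\cL)$ into $H^2(\Gal(L/E),L^\times)$. Let $\chi$ generate $H^{1,0}(\cL)=\Hom(\Gal(L/E),\Z/p)$. Since $L/E$ is cyclic, every element of $H^2(\Gal(L/E),L^\times)$ is the Bockstein of $\chi\cdot\{b\}$ for some $b\in E^\times$. So $\gamma|_\cL=\chi\cdot\{b\}$ for some $b$. Its square vanishes, because $\chi$ has odd degree and $p$ is odd.
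\end{proof}

The following computation is where we use that the degree of $D$ exceeds $p$.

\begin{lem}\label{lem:steenrod}
For $\Theta=\beta P^{p+1}\beta P^1$ we have $\eps(\Theta(\delta\gamma))=\pm a_1b_1\neq0$.
\end{lem}

\begin{proof}
Put $\nu=P^1\delta\in H^{2p+1,p}(\cX)$ and $\mu=\beta\nu\in H^{2p+2,p}(\cX)$. We have $P^1\gamma=\gamma^p$, and $P^i\gamma=0$ for $i\ge2$ \cite[Lemmas~9.8 and~9.9]{V03a}. Since $\beta\delta=0$ and $\beta(\gamma^p)=0$, the Cartan formula gives
\[
\beta P^1(\delta\gamma)=\beta(\nu\gamma+\delta\gamma^p)=\mu\gamma-\nu\delta.
\]
We apply $\eps\beta P^{p+1}$ to each of the two terms, using Lemma~\ref{lem:edge}.

For the first term,
\[
\beta P^{p+1}(\mu\gamma)=(\beta P^{p+1}\mu)\gamma+(P^{p+1}\mu)\delta+(\beta P^p\mu)\gamma^p.
\]
We have $\eps(\gamma)=0$. We also have $\eps(P^{p+1}\mu)=0$, since $P^{p+1}$ vanishes on cycles of codimension $p$. So this term contributes nothing.

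For the second term,
\[
\beta P^{p+1}(\nu\delta)=\sum_{i+j=p+1}\bigl((\beta P^j\nu)(P^i\delta)-(P^j\nu)(\beta P^i\delta)\bigr).
\]
The leading terms of $\delta$ and $\nu$ are $[z]$ and $[z^p]$. The total reduced power sends $z$ to $z+z^p$, and $z^p$ to $z^p+z^{p^2}$. So $\ell(P^i\delta)=0$ unless $i\in\{0,1\}$, and $\ell(P^j\nu)=0$ unless $j\in\{0,p\}$. If a class has zero leading term, then $\eps$ kills both the class and its Bockstein. Hence only $(i,j)=(1,p)$ contributes.

Now $\ell(P^p\nu)=[z^{p^2}]$. This gives $\eps(P^p\nu)=0$ and $\eps(\beta P^p\nu)=\pm b_1$. Since $\eps(\nu)=a_1$, the total is $\pm a_1b_1$. It is nonzero by \eqref{eq:ext} with $k=2$.
\end{proof}

\begin{thm}\label{thm:odd}
Theorem~\ref{thm:generic} holds for odd $p$.
\end{thm}

\begin{proof}
We may assume that $F$ is perfect. We work in $\DM(F,\Z/p)$, and view $G$ as the subgroup $c=1$ of $G_p(D)$. On $G_p(D)$ the unit $\Nrd$ is a $p$-th power. So the pullback of $\lambda$ lifts to a morphism
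\[
\sigma_p\colon M(G_p(D))\to N(1)[1].
\]
Its restriction to $G$ differs from $\sigma$ by an element of $H^{0,1}(G)=\mu_p(F)$. Such an element extends to $G_p(D)$, so we may assume that $\sigma_p$ extends $\sigma$. Put
\[
w=\sigma_p\cap\gamma^2\in H^{5,3}(G_p(D)\times\tX).
\]

Suppose that $(\xi,1)$ is $R$-trivial. Let $K$ be the perfect closure of $F(G)$. There are an open subset $U\subset\A^1_K$ and a morphism $f\colon U\to G_p(D)$ with $f(0)=(\xi,1)$ and $f(1)=1$. Consider the Gysin triangle
\[
\bigoplus_{v\in\A^1_K-U}M(v)(1)[1]\to M(U)\to M(\A^1_K).
\]
By cancellation \cite{V10}, the restriction of $\sigma_p\circ f$ to $M(v)(1)[1]$ has the form $\rho_v(1)[1]$, for some $\rho_v\colon M(v)\to N_K$. The residue of $f^*w$ at $v$ is then $\pm\rho_v\cap\gamma^2$. This vanishes by Lemma~\ref{lem:residue} with $E=K(v)$. So $f^*w$ extends to $\A^1_K\times\tX_K$, and its values at $0$ and $1$ agree. The value at $1$ is zero, because $\sigma$ vanishes at the identity.

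Thus $\sigma\cap\gamma^2\in H^{5,3}(G\times\tX)$ vanishes at the generic point of $G$. By \eqref{eq:BL}, the groups $H^{5-2i,3-i}(\tX_E)$ vanish for all $i\ge1$ and all $E$. So Lemma~\ref{lem:support} gives $\sigma\cap\gamma^2=0$. Since $\sigma$ is defined over $\Z_{(p)}$, the operation $\sigma\cap-$ commutes with $\beta$ up to sign. As $\beta(\gamma^2)=2\delta\gamma$, we obtain $\sigma\cap\delta\gamma=0$.

By Proposition~\ref{prop:realize}, some $y\in H^{5,3}(G)$ has variation $\delta\gamma$. Let $\Theta$ be as in Lemma~\ref{lem:steenrod}. The class $\Theta y$ lies in $H^{2j+1,j}(G)$ with $j=p^2+p+1$, so it is zero by \eqref{eq:chow}. By Lemma~\ref{lem:variation}, its variation satisfies $\eps(\Theta(\delta\gamma))=0$. This contradicts Lemma~\ref{lem:steenrod}.
\end{proof}

\section{The generic element at the prime two}\label{sec:two}

In this section $p=2$ and $n=8$. Lemma~\ref{lem:residue} is no longer available, so we parametrize the $R$-trivial points explicitly instead.

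Since $D$ has exponent $2$, it has a symplectic involution $*$. Let $\Sym\subset D$ be the space of symmetric elements. The \emph{pfaffian norm} $\Nrp$ is the polynomial of degree $4$ on $\Sym$ with $\Nrp^2=\Nrd$ and $\Nrp(1)=1$ \cite[\S2]{KMRT}. It is defined in the same way on hermitian matrices over $D$.

\begin{lem}\label{lem:relations}
Let $K/F$ be a field extension such that $D_K$ is a division algebra, and let $(x,c)\in G_2(D)(K)$ be $R$-trivial. Then there are symmetric elements $s_i\in D_K^\times$ and elements $v_j\in D_K^\times$ such that
\[
x=s_1\cdots s_r\,[v_1,v_2]\cdots[v_{2g-1},v_{2g}],\qquad c=\Nrp(s_1)\cdots\Nrp(s_r).
\]
\end{lem}

\begin{proof}
The Dieudonn\'e determinant identifies $K_1(D_K)$ with the abelianization of $D_K^\times$. Let $\Sigma\subset K_1(D_K)\times K^\times$ be the subgroup generated by the pairs $([s],\Nrp s)$ with $s$ symmetric. We must show that $([x],c)\in\Sigma$.

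First, $([B],\Nrp B)\in\Sigma$ for every invertible hermitian matrix $B$ over $D_K$. Indeed, write $B=C^*\,\mathrm{diag}(s_i)\,C$, and let $v$ represent the determinant of $C$. Then $[B]=[v^*v]\prod[s_i]$ and $\Nrp B=\Nrd(v)\prod\Nrp(s_i)$, while $\Nrp(v^*v)=\Nrd(v)$.

Next, let $E/K$ be a finite field extension, $Q$ a right $D_E$-module of even reduced dimension $2m$, and $u\in E^\times$. We claim that
\begin{equation}\label{eq:transfer}
\bigl(\det\nolimits_{D_K}(u\mid Q),\,N_{E/K}(u)^m\bigr)\in\Sigma.
\end{equation}
The module $Q$ has a nondegenerate hermitian form over $(D_E,*)$. This follows from Morita theory: if $D_E$ is not split, such forms exist on all modules, and if $D_E$ is split, they correspond to alternating forms in dimension $2m$. Composing with a nonzero $K$-linear map $E\to K$ gives a nondegenerate hermitian form over $D_K$, for which $E$ acts by self-adjoint operators. Let $B$ be its Gram matrix, and let $B_u$ be the product of $B$ and the matrix of $u$. Then $B_u$ is hermitian. Moreover $\Nrp(B_u)/\Nrp(B)=N_{E/K}(u)^m$, since both sides are polynomials in $u$ with the same square and the same value at $1$. Now \eqref{eq:transfer} follows from the previous paragraph.

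Finally, let $(y(t),b(t))$ be a rational curve in $G_2(D)_K$ with value $(x,c)$ at $0$ and value $1$ at $1$. We want to show that
\[
\bigl([y(0)]/[y(1)],\ b(0)/b(1)\bigr)\in\Sigma.
\]
Scalars are symmetric, so we may multiply the curve by $(q,q^4)$ for any $q\in K[t]$ with $q(0)q(1)\ne0$. We may thus assume that $y\in D_K[t]$, and then $b\in K[t]$.

Let $Q=D_K[t]/yD_K[t]$, and let $y'$ be the monic generator of $yD_K[t]$. Then $t$ acts on $Q$ by the companion matrix of $y'$, so $\det(t_0-t\mid Q)=[y'(t_0)]$ for every scalar $t_0$ with $y'(t_0)\neq0$. Filter the primary components of $Q$ by powers of the corresponding monic irreducible polynomials $f\in K[t]$. The associated graded module is a sum of modules $Q_f$ over $D\otimes E_f$, where $E_f=K[t]/(f)$. Taking reduced norms shows that the reduced dimension of $Q_f$ is the multiplicity of $f$ in $\Nrd(y)=b^2$. So it equals $2m_f$, where $m_f$ is the multiplicity of $f$ in $b$. With $u=t/(t-1)$, we get
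\[
[y(0)]/[y(1)]=\prod_f\det(u\mid Q_f),\qquad b(0)/b(1)=\prod_fN_{E_f/K}(u)^{m_f},
\]
and we conclude by \eqref{eq:transfer}.
\end{proof}

We now parametrize these expressions in the case $c=1$. Fix $r\ge1$ and $g\ge0$. Let $S\subset\Sym$ be the hypersurface $\Nrp=1$, and put
\[
\widetilde\Gamma=S^r\times G^{2g},\qquad \Delta=\ker(\mu_4^r\xrightarrow{\ \text{product}\ }\mu_4)\times\mu_8^{2g},\qquad\Gamma=\widetilde\Gamma/\Delta,
\]
where $\Delta$ acts freely by scalar multiplication. The word in Lemma~\ref{lem:relations} is $\Delta$-invariant, so it defines a morphism $\pi\colon\Gamma\to G$.

Any tuple $(s_i,v_j)$ over $K$ with $\prod\Nrp(s_i)=1$ determines a $K$-point of $\Gamma$. Indeed, over a separable closure we can rescale the tuple into $\widetilde\Gamma$ without changing $s_1\cdots s_r$, and this rescaling is unique up to $\Delta$.

\begin{lem}\label{lem:pullback}
For every $y\in H^{3,2}(G,\Z_{(2)})$ we have $\pi^*(\beta P^1y)=0$ in $\Ch^3(\Gamma)$.
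\end{lem}

\begin{proof}
Over $\bar F$, the variety $S$ is the variety $S_8$ of alternating $8\times8$ matrices with pfaffian $1$. The first row defines a Zariski locally trivial fibration $S_{2j}\to\A^{2j-1}-0$ with fiber $S_{2j-2}\times\A^{2j-2}$, and $S_2$ is a point. Hence $H^{3,2}(S_{\bar F},\Z_{(2)})=0$, and $S_{\bar F}$ is connected and has no \'etale cohomology with $\Z/2^i$-coefficients in degrees $1$ and $2$. The statement on \'etale cohomology also holds for $\SL_8$, and so for $\widetilde\Gamma_{\bar F}$.

We have $H^{3,2}(\SL_8\times\SL_8,\Z)=H^{3,2}(\SL_8,\Z)^{\oplus2}$ by \cite[Theorem~4.2]{Su91}. So the pullback of $y_{\bar F}$ along a product of maps is the sum of the pullbacks. It vanishes along commutators and along $S_{\bar F}\to G_{\bar F}$, hence it vanishes on $\widetilde\Gamma_{\bar F}$. By transfer, $\pi^*y$ is killed by some power $2^i$. It is therefore the integral Bockstein of a class in
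\[
H^{2,2}(\Gamma,\Z/2^i)=H^2_\et(\Gamma,\mu_{2^i}^{\otimes2}).
\]

The group $\Delta$ is a product of groups $\mu_{m_j}$ with $m_j\in\{4,8\}$. Let $V$ be a product of punctured affine spaces of large dimension, one for each factor, on which $\Delta$ acts by scalars. Put $B=V/\Delta$ and $\Gamma'=(\widetilde\Gamma\times V)/\Delta$. The projection $\Gamma'\to\Gamma$ induces an isomorphism on motivic cohomology in weights at most $3$. The projection $\Gamma'\to B$ is \'etale locally trivial with fiber $\widetilde\Gamma$, so it induces an isomorphism on $H^2_\et(-,\mu_{2^i}^{\otimes2})$ by the Leray spectral sequence. Hence the pullback of $y$ to $\Gamma'$ comes from $H^{3,2}(B,\Z_{(2)})$.

It remains to see that $\beta\colon H^{5,3}(B)\to\Ch^3(B)$ is zero. Its image consists of reductions of elements of $\CH^3(B)$ that are killed by $2$. But $\CH^3(B)$ is the degree $3$ part of $\Z[t_j]/(m_jt_j)$ \cite{Tot}, which is a sum of cyclic groups of order $4$ or $8$. In such a group, every element killed by $2$ is divisible by $2$.
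\end{proof}

\begin{rem}
For an algebra of degree $4$, the factors $\mu_4$ of $\Delta$ become $\mu_2$, and the last step fails. This matches the exception in Theorem~\ref{thm:main}.
\end{rem}

The variety $\Gamma$ is not proper, but the index of $D$ drops along its boundary. We control the boundary with the following vanishing line.

\begin{lem}\label{lem:line}
Let $K/F$ be a field extension such that $\cd_2K\le\kappa$ and $D_K$ is not a division algebra. Then $H^{a,b}(\tX_K)=0$ whenever $b\ge3(a-2b)+7\kappa+21$.
\end{lem}

\begin{proof}
The algebra $D_K$ is Brauer equivalent to an algebra of degree $4$. So we can compute $\tX_K$ from a Severi--Brauer variety $Y$ of dimension $3$.

Let $\alpha$ be the morphism from the \'etale site to the Nisnevich site. For $j\in\Z$, let $\mathcal Q(j)$ be the cone of $\Z/2(j)\to R\alpha_*\mu_2^{\otimes j}$, where $\Z/2(j)=0$ for $j<0$. By the norm residue theorem, $\mathcal Q(j)=\tau_{>j}R\alpha_*\mu_2^{\otimes j}$. Hence the group $H^t(-,\mathcal Q(j))$ vanishes on $Y$ and on $\Spec K$ unless $t\ge0$ and $j<\kappa+3$.

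Since $\tX_K$ has no \'etale cohomology, we have $H^{a,b}(\tX_K)=H^{a-1}(\tX_K,\mathcal Q(b))$. This group is built from subquotients of the groups $H^t(Y^s,\mathcal Q(b))$ with $s\ge0$ and $s+t=a-1$. For $s\ge1$, the projective bundle formula expresses $H^t(Y^s,\mathcal Q(b))$ as a sum of groups $H^{t-2i}(Y,\mathcal Q(b-i))$ with $0\le i\le3(s-1)$. So if $H^{a,b}(\tX_K)\ne0$, there are $s$ and $i$ with
\[
0\le i\le3s,\qquad a-1-s\ge2i,\qquad b-i<\kappa+3.
\]
The last two inequalities give $s<a-2b+2\kappa+6$. Therefore $b<3s+\kappa+3<3(a-2b)+7\kappa+21$.
\end{proof}

\begin{thm}\label{thm:two}
Theorem~\ref{thm:generic} holds for $p=2$.
\end{thm}

\begin{proof}
Suppose that $(\xi,1)$ is $R$-trivial. We first arrange that $\cd_2F$ is finite. The algebra and the rational curve are defined over a finitely generated subfield, so we may assume that $F$ is finitely generated. In characteristic zero, we also replace $F$ by the function field of the quadric $x_1^2+\dots+x_9^2=0$. By Merkurjev's index reduction theorem \cite[\S30]{EKM}, $D$ remains a division algebra unless it contains a homomorphic image of the even Clifford algebra of this quadric. That is impossible, as the Clifford algebra is simple of dimension $256$. A finitely generated field that is not formally real has finite $2$-cohomological dimension. Finally, we pass to the perfect closure.

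The class $\sigma\cap\delta$ lies in $H^{4,2}(G\times\tX,\Z_{(2)})$, which is zero by \eqref{eq:BL}. By Proposition~\ref{prop:realize}, some $y\in H^{3,2}(G,\Z_{(2)})$ has variation $\delta$. Put
\[
h=\beta P^1y\in\Ch^3(G),\qquad\mu=P^2P^1\delta\in H^{9,4}(\cX).
\]
Then $h$ has variation $\beta P^1\delta$. By Lemma~\ref{lem:edge}, we have $\eps(\beta P^1\delta)=[d(z^2)/2]=a_0^2$ and $\eps(\mu)=a_2$. Since $a_0^2a_2^j\ne0$ by \eqref{eq:ext} with $k=3$, Lemma~\ref{lem:variation} shows that
\begin{equation}\label{eq:nonzero}
h\mu^j\neq0\ \text{ on }G\times\cX\text{ for all }j\ge0.
\end{equation}
We will contradict this.

The algebra $D$ remains a division algebra over $F(G)$, since $G$ is smooth and has a rational point. By Lemma~\ref{lem:relations}, the morphism $\pi\colon\Gamma\to G$ has a rational section for suitable $r$ and $g$. Let $C\subset\Gamma$ be the closure of this section. Put
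\[
\Pi=\Pp(\Sym)^r\times\Pp(D)^{2g},
\]
and let $\Pi^\circ\subset\Pi$ be the open subset where all coordinates are invertible elements of $D$. The natural map $\Gamma\to\Pi^\circ$ is finite. Together with $\pi$, it gives a finite map $\iota\colon\Gamma\to\Pi^\circ\times G$. Let $\bar C$ be the closure of $\iota(C)$ in $\Pi\times G$, and put
\[
\zeta=[\bar C]\cdot\mathrm{pr}_G^*(h)\in\Ch^m(\Pi\times G),\qquad m=\dim\Pi+3.
\]
Since $\bar C\to G$ is birational, we have $\mathrm{pr}_{G*}\zeta=h$. The restriction of $\zeta$ to $\Pi^\circ\times G$ is $\iota_*([C]\cdot\pi^*h)$, which vanishes by Lemma~\ref{lem:pullback}.

Now consider the class
\[
\partial(\zeta\mu^j)\in H^{2m+9j+1,\,m+4j}(\Pi\times G\times\tX).
\]
It vanishes over $\Pi^\circ\times G$. At every point of the complement, $D$ has a nonzero element that is not invertible, and the residue field has $\cd_2$ at most $\kappa=\cd_2F+\dim(\Pi\times G)$. For large $j$ we have
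\[
m+4j-i\ge3(j+1)+7\kappa+21\qquad\text{for all }0\le i\le\dim(\Pi\times G).
\]
So Lemmas~\ref{lem:line} and~\ref{lem:support} give $\partial(\zeta\mu^j)=0$. Hence $\zeta\mu^j$ comes from $H^{2m+9j,\,m+4j}(\Pi\times G)$, which is zero by \eqref{eq:chow}.

By the projective bundle formula, the cohomology of $\Pi\times G\times\cX$ is free over that of $G\times\cX$, on monomials in the hyperplane classes. The coefficient of the top monomial in $\zeta\mu^j$ is $h\mu^j$. So $h\mu^j=0$, contradicting \eqref{eq:nonzero}.
\end{proof}

\section{The classification}\label{sec:end}

We can now put everything together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (3) implies (1) by Lemma~\ref{lem:birational} and Propositions~\ref{prop:inner} and~\ref{prop:outer}. We saw in Section~\ref{sec:recall} that (1) implies (2).

Suppose that (3) fails at a prime $p$. Thus $p\mid e$ and $p^2\mid d$, and if $p=2$ then $8\mid d$ or $4\mid e$. To show that (2) fails, we are free to extend $F$. So we may assume that $G$ is inner. Put $n=8$ if $p=2$ and $8\mid d$, and put $n=p^2$ otherwise.

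Over the function field of the variety of right ideals of reduced dimension $n$, the algebra $A$ has index $n$ \cite{Bla}. We then pass to the function field of the Severi--Brauer variety of $A^{\otimes p}$. By \cite{SVdB}, the new index of $A$ is the smallest index among the algebras $A^{\otimes(1+pi)}$, and all of these have index $n$. We may therefore assume that $A$ is Brauer equivalent to a division algebra $D$ of degree $n$ and exponent $p$. By Lemma~\ref{lem:birational}, it suffices to show that $G_e(D)$ is not universally $R$-trivial.

If $n\ne4$, consider the homomorphism $G_e(D)\to G_p(D)$ given by $(x,c)\mapsto(x,c^{e/p})$. It sends $(\xi,1)$ to $(\xi,1)$, which is not $R$-trivial by Theorem~\ref{thm:generic}.

If $n=4$, then $4\mid e$, and $(x,c)\mapsto xc^{-e/4}$ is a retraction of $G_e(D)$ onto $\SL_1(D)$. We have $\SL_1(D)(K)/R=\SK_1(D_K)$, and this group is nonzero for $K=F(\SL_1(D))$ by \cite{Me93}.
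\end{proof}

\end{document}
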